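\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\U}{\mathcal U}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Mod}{\mathrm{Mod}}

\begin{document}

\title[Undecidability of fillability]{Symplectic fillability of contact
5-manifolds is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that no algorithm decides whether a closed contact
5-manifold is Stein, Liouville, strongly, or weakly fillable. More
precisely, a computable sequence of contact 5-manifolds is constructed
whose Stein fillable members cannot be separated by an algorithm from
the members having no weak filling. An obstruction to the fillability
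of $S^1$-invariant contact structures is given in terms of finite
2-quotients of fundamental groups.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $(M,\ker\beta)$ be a closed contact manifold of dimension $2k+1$,
oriented by $\beta\wedge(d\beta)^k$. A compact symplectic manifold
$(X,\omega)$ with oriented boundary $M$ is a {\it weak filling} of $M$ if
\begin{equation}\label{weak}
\beta\wedge(\omega|_{TM}+t\,d\beta)^k>0\qquad\text{for all } t\geq 0
\end{equation}
(see \cite{MNW}). This is the most general of the usual notions of
filling: Stein fillings are Liouville, Liouville fillings are strong,
and strong fillings are weak. To determine which contact manifolds are
fillable is one of the central problems of contact topology. For planar
contact 3-manifolds, Wendl \cite{We} reduced strong and Stein
fillability to a factorization problem in mapping class groups. In
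higher dimensions, Bowden, Crowley, and Stipsicz \cite{BCS} gave a
bordism criterion for an almost contact class to contain some Stein
fillable structure. For a given contact structure there are many
obstructions (see, for example, \cite{MNW}, \cite{BGM}, \cite{BGMZ}), but
no general criterion. This leaves the question whether fillability can
be decided by an algorithm.

The closest results of this kind are due to Seidel \cite{Se} and McLean
\cite{McL}, who proved that the contactomorphism problem is undecidable
for contact structures on spheres of large dimension. All their contact
spheres are Stein fillable. To our knowledge, none of the four
fillability problems has been shown to be undecidable in any dimension.

We prove (Theorem \ref{main} and Corollary \ref{cor}) that all four are
undecidable in dimension five, as is every property which follows from
Stein fillability and implies weak fillability. In particular
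(Corollary \ref{cr}), one cannot decide whether a contact structure on a
closed 5-manifold is induced by a CR structure. We make no claim about
the problem restricted to dimension three, or to a fixed dimension
greater than five.

The manifolds that we use have a simple finite description. Two
factorizations $s_+$, $s_-$ of one mapping class into positive Dehn
twists give two Stein fillings $W_+$, $W_-$ of one contact 3-manifold
$Y$, and the manifold $M(s_+,s_-)=(W_+\cup_Y W_-)\times S^1$ has a
natural contact structure (see section \ref{contact}). It is Stein
fillable if $s_+$ and $s_-$ are Hurwitz equivalent. On the other hand, we
show (Theorem \ref{obstr}) that if it is weakly fillable and
$b_1(W_+\cup_YW_-)=0$, then the same homomorphisms from $\pi_1(Y)$ to
finite 2-groups extend over $W_+$ and over $W_-$. This is a non-abelian
version of the homological obstructions of Bowden, Gironella, Moreno, and
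Zhou (\cite{BGM}, \cite{BGMZ}). As in \cite{BGM}, the proof uses a cap of
the type introduced in \cite{MNW} and a degree argument for holomorphic
spheres, which goes back to the Eliashberg--Floer--McDuff theorem
\cite{Mc}. In sections \ref{groups}--\ref{fact} we construct
factorizations for which no algorithm separates these two situations
(Theorem \ref{words}). Here we use Kulikov's doubling formula for the
full twist and his method of imposing a relation by conjugating a part
of a factorization \cite{Ku}.

\section{Finite 2-quotients of finitely presented groups}\label{groups}

Fix two disjoint recursively enumerable sets $N_0,N_1\subset\mathbb N$
which are {\it recursively inseparable}, that is, no recursive set
contains $N_0$ and is disjoint from $N_1$. The following statement is a
variant of results of Gurevich \cite{Gu} on finite semigroups and of
Slobodskoi and Kharlampovich on finite groups and finite nilpotent groups
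(see \cite{Kh} and \cite[Section 2]{BW}). We need this particular form,
so we give a proof.

\begin{lem}\label{G0}
There are a finitely presented group $G_0$, whose generators have order
at most two, and a computable sequence of words $u_n$ such that
\begin{itemize}
\item[(i)] $u_n=1$ in $G_0$ for $n\in N_0$;
\item[(ii)] for $n\in N_1$ the word $u_n$ is non-trivial in some finite
quotient of $G_0$ which is a 2-group.
\end{itemize}
\end{lem}

\begin{proof}
Take a deterministic Turing machine with two halting states $q_0,q_1$
which halts in $q_i$ on every input $n\in N_i$. A configuration is a
word $\vdash v\,q\,v'\dashv$, where $q$ is a state and $v,v'$ are words in
the tape alphabet. Let $k_n$ be the initial configuration for the input
$n$. The machine is described by finitely many rewriting rules
$\ell\to\ell'$ of the forms
\[
qa\to a'q',\qquad cqa\to q'ca',\qquad
{\vdash}\,qa\to{\vdash}\,q'\square a',\qquad
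q\,{\dashv}\to q\,\square\,{\dashv},
\]
where $q$ is not a halting state and $\square$ is the blank. A rule,
applied in either direction, takes configurations to configurations. At
most one rule applies forwards to a given configuration, and no rule
decreases the length. In all configurations and rules, insert a new
letter $\ast$ after every letter. The above properties persist, and now
no configuration contains the square of a letter. Denote the resulting
alphabet by $\mathcal X$.

Put $\Lambda=\Z_2\langle\mathcal X\rangle/(x^2,\ x\in\mathcal X)$, where
$\Z_2=\Z/2\Z$. This is the group algebra of the free product $\Phi$ of
the groups of order two generated by the elements $1+x$. Let
$\mathfrak m$ be the two-sided ideal generated by $\mathcal X$, and $I$
the two-sided ideal generated by $q_0$ and all the differences
$\ell-\ell'$. Clearly, $k_n\in I$ for $n\in N_0$.

Let $n\in N_1$, and let $K$ be the set of configurations from which the
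machine reaches the same halting configuration as from $k_n$. Their
lengths are less than some $d$. The set $K$ is closed under the rules in
both directions, and its words contain neither $q_0$ nor the square of a
letter. Therefore the sum of the coefficients of the words of $K$ is a
well-defined linear function on $\Lambda/(I+\mathfrak m^d)$. It takes the
value 1 at $k_n$. Hence
\begin{equation}\label{survive}
k_n\notin I+\mathfrak m^d .
\end{equation}

We pass to groups by imitating triangular matrices. Adjoin to $\Phi^3$
three generators $e_{12},e_{23},e_{13}$ subject to
\[
e_{ij}^2=1,\qquad [e_{12},e_{23}]=e_{13},\qquad
[e_{12},e_{13}]=[e_{23},e_{13}]=1,
\]
and require $e_{ij}$ to commute with the finitely generated subgroup
$\{g_i=g_j\}$ of $\Phi^3$. The conjugate $ge_{ij}g^{-1}$, where
$g=(g_1,g_2,g_3)$, depends only on $g_ig_j^{-1}$; denote it by
$e_{ij}(g_ig_j^{-1})$. Conjugating the relations, we see that for all
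$g,h\in\Phi$ the element $e_{13}(h)$ commutes with $e_{12}(g)$ and
$e_{23}(1)$, and hence with their commutator $e_{13}(g)$. So
$g\mapsto e_{13}(g)$ extends to a homomorphism $e$ defined on the
additive group of $\Lambda$. The conjugation by $(g,1,h^{-1})$ takes
$e(v)$ to $e(gvh)$.

Define $G_0$ by adding the relations $e(v)=1$ for the finitely many
generators $v$ of $I$, and put $u_n=e(k_n)$. Then $e(I)=1$, which gives
(i). For $n\in N_1$, send $\Phi^3$ to the diagonal matrices and $e_{ij}$
to the elementary matrices of size 3 over the finite ring
$\Lambda/(I+\mathfrak m^d)$. All the relations hold. The image consists
of upper triangular matrices with diagonal entries in $1+\mathfrak m$, so
it is a finite 2-group. The image of $u_n$ has the entry $k_n$ in the
corner, which is non-zero by (\ref{survive}).
\end{proof}

Let $\F_m$ be the free group on $x_1,\dots,x_m$. For a set $J$ of
indices, $x_J$ denotes the product of the $x_j$, $j\in J$, in increasing
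order.

\begin{prop}\label{G}
There are an even number $m$, a family $\mathcal J$ of non-empty proper
subsets of $\{1,\dots,m\}$ of even cardinality, an index $i_0$, and a
computable sequence $u_n\in\F_m$ such that the group
\[
G=\langle\, x_1,\dots,x_m\mid x_J=1,\ J\in\mathcal J\,\rangle
\]
has the following properties:
\begin{itemize}
\item[(i)] $x_i^2=1$ for all $i$, and $x_1\cdots x_m=1$;
\item[(ii)] the subgroup $G^{\rm even}$ of the words of even length has
finite abelianization;
\item[(iii)] $u_n=1$ in $G$ for $n\in N_0$;
\item[(iv)] for $n\in N_1$ there is a homomorphism $\psi$ from $G$ to a
finite 2-group such that $\psi(u_n)$ and $\psi(x_{i_0})$ do not commute.
\end{itemize}
\end{prop}

\begin{proof}
Put $G=(G_0*\langle a\rangle)\times\langle z\rangle$, where $a$ and $z$
have order two. As generators take the involutions $z$, $az$, and $gz$,
where $g$ runs over the generators of $G_0$. Every relator has even
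length. The words of even length form the subgroup
$G_0*\langle a\rangle$, and its abelianization is finite. If $u_n$ is
non-trivial in a finite 2-group $Q$ which is a quotient of $G_0$, map $G$
to the wreath product $\Z_2\wr Q$ by sending $z$ to 1 and $a$ to the
generator of one of the factors $\Z_2$. Then the images of $u_n$ and $az$
do not commute.

Choose finitely many defining relators which are non-empty positive
words, and include among them $y^2$ and $y^4$ for each generator $y$.
Write them one after another to get a word $y_1\cdots y_m$. Let
$\mathcal J$ consist of the intervals occupied by the relators and of all
the pairs $\{i,j\}$ with $y_i$ and $y_j$ the same letter. Each letter
occurs at least three times, so the relations given by the pairs say
exactly that $x_i^2=1$ and that $x_i=x_j$ for equal letters. Thus
$x_i\mapsto y_i$ gives the required presentation. It remains to take
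$y_{i_0}=az$ and to rewrite $u_n$ in the $x_i$.
\end{proof}

From now on $m$, $\mathcal J$, $i_0$, $u_n$, and $G$ are fixed.

\section{Disc pushing braids}\label{braids}

We regard the braid group $Br_{2m}$ as the mapping class group of a disc
with $2m$ marked points on a diameter. Join a base point on the boundary
to the marked points by straight segments. The loops along these
segments form a base $x_1,\dots,x_{2m}$ of the fundamental group
$\F_{2m}$ of the punctured disc, numbered so that $x_1\cdots x_{2m}$ is
the boundary. For $J\subset\{1,\dots,2m\}$, let $D_J$ be a regular
neighbourhood of the union of the segments with numbers in $J$, pushed
off the boundary. The curve $\partial D_J$ represents $x_J$. Denote by
$T_J$ the positive Dehn twist along it, so that $T_J(x_j)=x_Jx_jx_J^{-1}$
for $j\in J$. Put
\[
L=\{1,\dots,m\},\qquad R=\{m+1,\dots,2m\},
\]
and let $h_i$, $i\in L$, be the positive half-twist in $D_{\{i,m+i\}}$.
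Kulikov's doubling formula \cite[Section 2]{Ku} is the identity
\begin{equation}\label{double}
T_{L\cup R}=T_L^2\,T_R^2\,(h_m\cdots h_1)^2 .
\end{equation}
(In \cite{Ku} the half-twist $h_i$ is denoted by $c_{m,i}$. It is defined
there as the conjugate of the $m$-th standard generator by a braid taking
$x_m,x_{m+1}$ to $x_i,x_{m+i}$.)

Let $\mathcal P\subset Br_{2m}$ consist of the classes of the
homeomorphisms which are the identity on $D_R$ and become isotopic to the
identity when the marked points in $D_R$ are forgotten. They are obtained
by pushing $D_R$ around the first $m$ points. The Birman exact sequence
(see \cite[Section 4.2]{FM}) gives a central extension
\[
1\to\langle T_R\rangle\to\mathcal P\stackrel{\pi}{\to}\F_m\to 1 .
\]
Here $\pi(w)$ is the class of the loop $\delta\cdot w(\delta)^{-1}$ in the
complement of the first $m$ points, and $\delta$ is the short arc from
the base point to $\partial D_R$. The loops lying outside $D_R$ form the
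subgroup generated by $x_1,\dots,x_m,x_R$. Therefore, modulo the normal
closure of $x_R$,
\begin{equation}\label{action}
w(x_i)\equiv x_i,\qquad w(x_{m+i})\equiv\pi(w)^{-1}x_{m+i}\,\pi(w)
\qquad(w\in\mathcal P,\ i\in L).
\end{equation}
For $J\subset L$ we have
\begin{equation}\label{push}
P_J:=T_{J\cup R}T_J^{-1}\in\mathcal P,\qquad \pi(P_J)=x_J^{-1}.
\end{equation}
In particular, $\mathcal P$ is generated by $T_R$ and the elements
$P_{\{i\}}=T_{\{i\}\cup R}$.

The next lemma is an analogue of Mihailova's construction \cite{Mi}.
That construction was applied to the Hurwitz equivalence of braid
factorizations by Liberman and Teicher \cite{LT}.

\begin{lem}\label{member}
Let $H\subset Br_{2m}$ be generated by $T_R$, $h_1,\dots,h_m$, and the
twists $T_J$, $T_{J\cup R}$ with $J\in\mathcal J$. If $w\in\mathcal P$
and $\pi(w)$ is trivial in $G$, then $w\in H$.
\end{lem}

\begin{proof}
The arc defining $h_i$ crosses $\partial D_R$ once, and a regular
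neighbourhood of the union of this arc and $D_R$ is isotopic to
$D_{\{i\}\cup R}$. Let $b_i$ be the Dehn twist along the curve in $D_R$
which is disjoint from the arc and encloses all the marked points of
$D_R$ except the $(m+i)$-th one. This curve and
$\partial D_{\{i\}\cup R}$ bound an annulus with two marked points. The
lantern relation in this annulus reads
\[
(h_iT_R)^2=h_i^2\,(h_i^{-1}T_Rh_i)\,T_R=P_{\{i\}}\,b_i .
\]
Thus $P_{\{i\}}b_i\in H$. The braid $b_i$ is supported in $D_R$, so it
commutes with $\mathcal P$. Hence each $P_{\{i\}}$ normalizes
$H\cap\mathcal P$, and $H\cap\mathcal P$ is a normal subgroup of
$\mathcal P$. It contains $\ker\pi$ and all the $P_J$, $J\in\mathcal J$.
The lemma now follows from (\ref{push}).
\end{proof}

\section{Positive factorizations}\label{fact}

Let $F$ be a compact connected oriented surface with boundary and
$\Mod(F)$ its mapping class group relative to the boundary. A {\it
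positive factorization} is a finite sequence $s$ of positive Dehn twists
along homologically non-trivial curves, called its {\it vanishing
cycles}. We denote concatenation by a dot, and the result of conjugating
all the factors of $s$ by $g\in\Mod(F)$ by $g(s)$. We write $s\sim s'$ for
{\it Hurwitz equivalence}, which is generated by the moves
$g_1\cdot g_2\mapsto g_1g_2g_1^{-1}\cdot g_1$ on adjacent factors. Let
$\Pi(s)$ be the quotient of $\pi_1(F)$ by the normal closure of the
vanishing cycles of $s$.

The following claim is well known (compare \cite{Ku}, \cite{Au}).

\begin{claim}\label{central}
If the product of $s$ is central in $\Mod(F)$ and $g$ lies in the group
generated by the factors of $t$, then $g(s)\cdot t\sim s\cdot t$.
\end{claim}

\begin{proof}
A factorization with central product commutes with every factorization up
to Hurwitz equivalence. So for $t=t_1\cdot g\cdot t_2$ we get
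\[
s\cdot t\sim t_1\cdot g\cdot s\cdot t_2\sim t_1\cdot g(s)\cdot g\cdot t_2
\sim g(s)\cdot t .
\]
This applies to all conjugates of $s$, and the claim follows by
induction on the length of $g$ as a word in the factors of $t$ and their
inverses.
\end{proof}

\begin{thm}\label{words}
There are a surface $F$, a positive factorization $s_-$, and a computable
sequence of positive factorizations $s_n$ with the same product as $s_-$
such that
\begin{itemize}
\item[(i)] $\Pi(s_-)$ has finite abelianization;
\item[(ii)] $s_n\sim s_-$ for $n\in N_0$;
\item[(iii)] for $n\in N_1$ some homomorphism from $\pi_1(F)$ to a finite
2-group kills all the vanishing cycles of $s_-$, but not all those of
$s_n$.
\end{itemize}
\end{thm}

\begin{proof}
Let $F$ be the double covering of the disc branched at the $2m$ marked
points. The group $\pi_1(F)$ is the subgroup of the words of even length
in
\[
\Gamma=\langle\, x_1,\dots,x_{2m}\mid x_1^2=\dots=x_{2m}^2=1\,\rangle .
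\]
Lifting gives a homomorphism $Br_{2m}\to\Mod(F)$,
$w\mapsto\widetilde w$. Let $J$ be a non-empty proper subset of $L\cup R$
of even cardinality. Then $\partial D_J$ lifts to two curves, and
$\widetilde T_J$ is the product of the positive twists along them. Their
classes in $\pi_1(F)$ make up the conjugacy class of $x_J$ in $\Gamma$.
They are non-separating, since an arc between two marked points crossing
$\partial D_J$ once lifts to a closed curve meeting each of them once.
For $J=\{i,m+i\}$ the two curves are isotopic, and $\widetilde h_i$ is
the positive twist along either of them.

So the right hand side of (\ref{double}) lifts to a positive
factorization $s$. (Relations of this type in $\Mod(F)$ were obtained by
Korkmaz \cite{Ko}.) The product of $s$ is the product of the twists along
the two components of $\partial F$, which is central. Let $t$ be $s$
followed by the lifts of $T_J$ and $T_{J\cup R}$ for all
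$J\in\mathcal J$. Let $w_n\in\mathcal P$ be obtained from the word $u_n$
by replacing each $x_i$ by $P_{\{i\}}^{-1}$, so that $\pi(w_n)=u_n$. Put
\[
s_-=s\cdot t,\qquad s_n=\widetilde w_n(s)\cdot t .
\]
These factorizations have the same product.

The group $\Pi(s_-)$ is the subgroup of the words of even length in the
quotient of $\Gamma$ by the relations
\[
x_L=x_R=x_ix_{m+i}=x_J=x_{J\cup R}=1\qquad (i\in L,\ J\in\mathcal J).
\]
By Proposition \ref{G} (i), this quotient is $G$, with $x_{m+i}=x_i$.
Hence $\Pi(s_-)=G^{\rm even}$, which gives (i).

If $n\in N_0$, then $w_n\in H$ by Lemma \ref{member}. So
$\widetilde w_n$ lies in the group generated by the factors of $t$, and
(ii) follows from Claim \ref{central}.

Let $n\in N_1$, and consider the composition of
$\pi_1(F)\subset\Gamma\to G$ with the homomorphism $\psi$ of Proposition
\ref{G} (iv). It kills the vanishing cycles of $s_-$. One of the
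vanishing cycles of $s_n$ is conjugate in $\Gamma$ to
$w_n(x_{i_0}x_{m+i_0})$. By (\ref{action}), the image of this element is
$\psi(x_{i_0}u_n^{-1}x_{i_0}u_n)\neq 1$.
\end{proof}

\section{Invariant contact structures}\label{contact}

We recall the standard description of $S^1$-invariant contact structures
(see \cite{DG}, \cite[Section 5]{MNW}) in a form suited to the next
section. Let $(W_\pm,\lambda_\pm)$ be two connected Liouville fillings of
a closed connected contact 3-manifold $(Y,\xi)$, and let $V_\pm$ be their
completions. Enlarging $W_\pm$ inside $V_\pm$, we can assume that
$\lambda_+$ and $\lambda_-$ restrict to the same contact form $\alpha$ on
$Y$. Then
\[
V_\pm=W_\pm\cup\big([1,\infty)\times Y\big),\qquad
\lambda_\pm=r\alpha\ \text{ on } [1,\infty)\times Y,
\]
where $r$ is the coordinate on $[1,\infty)$.

In the rectangle $[1,3]\times[-1,1]$ with coordinates $(r,p)$, choose a
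smooth embedded arc $\kappa$, transverse to $r\partial_r+p\partial_p$,
which begins with the segment from $(1,1)$ to $(2,1)$, then stays in
$\{r\geq2\}$, and ends with the segment from $(2,-1)$ to $(1,-1)$. Put
\[
\Sigma=W_+\cup(\kappa\times Y)\cup W_-,\qquad
M(W_+,W_-)=\Sigma\times S^1,
\]
and define a 1-form, with $\theta$ the coordinate on $S^1$, by
\[
\beta=\lambda_\pm\pm d\theta\ \text{ on } W_\pm\times S^1,\qquad
\beta=r\alpha+p\,d\theta\ \text{ on }\kappa\times Y\times S^1 .
\]
Locally $M(W_+,W_-)$ is a hypersurface in
$(V_\pm\times T^*S^1,\lambda_\pm+p\,d\theta)$ transverse to the Liouville
field, so $\beta$ is a contact form. By Gray's theorem, the contact
manifold does not depend on $\alpha$ and $\kappa$, and it does not change
under homotopies of $\lambda_\pm$ through Liouville forms inducing $\xi$.

A positive factorization $s$ defines a Lefschetz fibration $W_s$ over the
disc with fibre $F$, and $\pi_1(W_s)=\Pi(s)$. Its boundary $Y$ is the open
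book with page $F$ whose monodromy is the product of $s$, and $W_s$ is a
Stein filling of the contact structure $\xi$ supported by this open book
(\cite{LP}, \cite{AO}). The space of contact forms supported by the open
book and the space of Liouville structures supported by the fibration are
contractible (\cite[Section 1]{LVW}). So the Liouville form on $W_s$ is
well defined up to homotopy through Liouville forms inducing $\xi$.
Consequently, two positive factorizations with the same product determine
a closed contact 5-manifold
\[
M(s_+,s_-)=M(W_{s_+},W_{s_-})
\]
(compare \cite{Br}).

\begin{claim}\label{stein}
If $s_+\sim s_-$, then $M(s_+,s_-)$ is Stein fillable.
\end{claim}

\begin{proof}
A Hurwitz move changes only the system of vanishing paths of a fibration.
Hence $W_{s_+}$ and $W=W_{s_-}$ are isomorphic as Lefschetz fibrations
relative to the boundary, and $M(s_+,s_-)$ is contactomorphic to
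$M(W,W)$. The latter is the boundary of the Weinstein domain
$W\times[-1,1]\times S^1$ with rounded corners. By Eliashberg's theorem
(see \cite{CE}), it is Stein fillable.
\end{proof}

\section{Fundamental groups of capped fillings}\label{caps}

We keep the notation $W_\pm$, $V_\pm$, $Y$, $\Sigma$, $\kappa$, $\beta$,
and write $M=M(W_+,W_-)$. Throughout this section we assume that
$H^1(\Sigma;\mathbb R)=0$ and that $(X,\omega)$ is a connected weak
filling of $M$.

Let $S^2$ be the sphere with cylindrical coordinates $(p,\theta)$,
$|p|\leq2$, and area form $dp\wedge d\theta$. The arc $\kappa$ cuts the
half-strip $[1,\infty)\times[-2,2]$ into two parts. Let $K$ be the closure
of the unbounded one. The {\it cap} is the 6-manifold
\begin{align*}
C={}&\big(W_+\times\{p\geq1\}\big)\cup\big(W_-\times\{p\leq-1\}\big)\\
&\cup\{(r,y,p,\theta)\in[1,\infty)\times Y\times S^2\mid (r,p)\in K\}
\end{align*}
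with the symplectic form $\Omega=d\lambda_\pm+dp\wedge d\theta$. Its
boundary is $M$ and is concave. The part $\{r>3\}$ of $C$ is the product
$(3,\infty)\times Y\times S^2$.

Since $H^1(\Sigma;\mathbb R)=0$, the form $\omega_M=\omega|_{TM}$ is
cohomologous to the pull-back of a closed 2-form $\eta$ on $\Sigma$. We
can assume that near $\kappa\times Y$ the form $\eta$ is pulled back from
$Y$. It then defines closed forms on $V_+$ and $V_-$ which agree on
$[1,\infty)\times Y$ and do not depend on $r$ there. Their pull-backs give
a closed form on $C$, also denoted by $\eta$.

The following is a version of the collar deformation of
\cite[Section 2]{MNW}.

\begin{claim}\label{glue}
For all small $\varepsilon>0$ the manifold $E=X\cup_MC$ has a symplectic
form equal to $\Omega+\varepsilon\eta$ on $C$.
\end{claim}

\begin{proof}
Write $\eta=\omega_M+d\gamma$ on $M$. Let $\chi$ be a function on $[0,1]$
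equal to 0 on $[0,1/3]$ and to 1 on $[2/3,1]$. On $[0,1]\times M$ consider
the closed form
\[
d(\tau\beta)+\varepsilon\big(\omega_M+d(\chi(\tau)\gamma)\big),
\qquad \tau\in[0,1].
\]
For $\tau\leq1/3$ its cube is
$3\,d\tau\wedge\beta\wedge(\tau\,d\beta+\varepsilon\omega_M)^2$, which is
positive by (\ref{weak}). For $\tau\geq1/3$ it is a small perturbation of
$d(\tau\beta)$. So it is symplectic. Its restrictions to the two boundary
components are $\varepsilon\omega_M$ and $d\beta+\varepsilon\eta$. By the
neighbourhood theorem for hypersurfaces, this collar can be glued to
$(X,\varepsilon\omega)$ on one side and to $(C,\Omega+\varepsilon\eta)$ on
the other. We absorb the collar into $X$.
\end{proof}

Choose almost complex structures on $V_\pm$ which are compatible with
$d\lambda_\pm$ and are equal to one cylindrical structure on
$[1,\infty)\times Y$. Then $r$ is plurisubharmonic there. Their products
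with the complex structure of $S^2$ define an almost complex structure $J$
on $C$ compatible with $\Omega$. The form $\eta$ is bounded in the
corresponding metric, so we can fix $\varepsilon$ such that
$\Omega+\varepsilon\eta$ tames $J$. Extend $J$ to a tame structure on $E$.
We call the spheres $\{v\}\times S^2$ contained in $C$ {\it vertical}.
They are $J$-holomorphic, with holomorphically trivial normal bundle, and
so they are Fredholm regular.

\begin{claim}\label{vertical}
A non-constant $J$-holomorphic sphere which meets $\{r>3\}$, or which is
contained in $C$, covers a vertical sphere.
\end{claim}

\begin{proof}
The sphere cannot lie in $W_\pm\times\{\pm p\geq1\}$, since $\Omega$ is
exact there. So in both cases $r$ has a maximum greater than 1 on it and
is subharmonic near the points of maximum. Hence $r$ is constant on the
sphere. The projection of the sphere to the exact symplectic manifold
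$[1,\infty)\times Y$ is holomorphic, and therefore constant.
\end{proof}

Identify $V_\pm$ with $V_\pm\times\{p=\pm2\}\subset E$. These are properly
embedded $J$-complex hypersurfaces containing no non-constant holomorphic
spheres. The class $A$ of the vertical spheres satisfies $c_1(A)=2$ and
$A\cdot V_+=1$. By positivity of intersections, a stable map of genus zero
in the class $A$ has exactly one component meeting $V_+$. This component
meets $V_+$ once and transversely. In particular, it is simple.

We use the following standard transversality theorem (\cite[Theorems 3.1.6
and 6.2.6]{MS}; see \cite[Section 5]{CM} for perturbations confined to an
open set). For a generic choice of $J$ in the interior of $X$, consider
the simple stable maps of genus zero in a class $A'$, modelled on a given
tree with $k$ edges, all of whose non-constant components meet the
interior of $X$. Then they form a smooth manifold of dimension
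$2c_1(A')-2k$. Fix such a $J$. By Claim \ref{vertical}, all simple
holomorphic spheres are then regular and have $c_1\geq0$.

Thus the holomorphic spheres in the class $A$ form a 4-manifold. Let $\U$
be the $S^2$-bundle over it consisting of the spheres with one marked
point, and let $\ev\colon\U\to E$ be the evaluation map. By Claim
\ref{vertical}, $\ev$ is a diffeomorphism over $\{r>3\}$. Let
$W'=V_+\setminus\{r>4\}$. Define $\varphi\colon\U\to W'$ by taking the
point where the sphere meets $V_+$ and applying the retraction
$V_+\to W'$ along the $r$-lines.

Call a stable map of genus zero in the class $A$, without marked points,
{\it singular} if it has more than one component. Let $B\subset E$ be the
union of the images of the singular maps. Let $B'\subset E\times W'$ be
the set of pairs $(x,v)$ such that some singular map passes through $x$
and meets $V_+$ at $v$.

\begin{claim}\label{small}
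The sets $B$ and $B'$ are compact. The map $\ev$ is proper over
$E\setminus B$, and $(\ev,\varphi)$ is proper over
$(E\times W')\setminus B'$. Each of $B$, $B'$ is covered by countably many
smooth images of manifolds of dimension at most $4$, and $B\cap V_+$ by
countably many smooth images of manifolds of dimension at most $2$.
\end{claim}

\begin{proof}
A vertical sphere carries all the symplectic area of $A$, so no component
of a singular map covers one. By Claim \ref{vertical}, all stable maps in
the class $A$, except vertical spheres, lie in the compact set
$E\setminus\{r>3\}$. The first two assertions now follow from Gromov
compactness.

A singular map has a component meeting $V_+$ and a non-constant component
disjoint from $V_+$. So the simple stable map with the same image
(\cite[Proposition 6.1.2]{MS}) has at least one node. Its Chern number is
at most 2, since all components have $c_1\geq0$. Such simple stable maps
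form countably many manifolds of dimension at most 2. On each of them the
point of intersection with $V_+$ is a smooth function. The choice of a
point on a component adds two dimensions.
\end{proof}

In the rest of this section, homology and cohomology have coefficients in
$\Z_2$, and $\int$ denotes the evaluation of a compactly supported class
of top degree on the fundamental class.

\begin{lem}\label{transfer}
Let $Z\to E\times W'$ be a finite covering, with projections
$\pr_1\colon Z\to E$ and $\pr_2\colon Z\to W'$, and let $f\colon\U\to Z$
be a lift of $(\ev,\varphi)$. Then there is a linear map
$\mathrm{tr}\colon H^j(Z)\to H^j(E)$ such that
\begin{itemize}
\item[(i)] $\int_E\mathrm{tr}(c)\cup b=\int_{\U}f^*c\cup\ev^*b$ for all
$b\in H_c^{6-j}(E\setminus B)$;
\item[(ii)] $\mathrm{tr}\circ\pr_1^*$ is the identity.
\end{itemize}
\end{lem}

\begin{proof}
Let $B''\subset Z$ be the preimage of $B'$. It is compact, and its
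5-dimensional Hausdorff measure is zero by Claim \ref{small}. So its
covering dimension is at most 4 (\cite[Chapter VII]{HW}), and its \v Cech
cohomology vanishes in degrees 5 and 6. Therefore
$H^6_c(Z\setminus B'')\to H^6_c(Z)$ is an isomorphism. Since $f$ is proper
over $Z\setminus B''$, we obtain a linear function
\[
\mu\colon H^6_c(Z)\simeq H^6_c(Z\setminus B'')
\stackrel{f^*}{\longrightarrow}H^6_c\big(\U\setminus f^{-1}(B'')\big)
\stackrel{\int}{\longrightarrow}\Z_2 .
\]
The map $\pr_1$ is proper. By Poincar\'e duality, we can define
$\mathrm{tr}(c)$ by
\[
\int_E\mathrm{tr}(c)\cup b=\mu(c\cup\pr_1^*b)\qquad
\text{for all } b\in H^{6-j}_c(E).
\]
Then (i) holds because $\pr_1(B'')\subset B$. The generator of
$H^6_c(E)=\Z_2$ can be supported in $\{r>3\}$, where $\ev$ is a
diffeomorphism. Hence $\mu\circ\pr_1^*=\int_E$, which gives (ii).
\end{proof}

\begin{lem}\label{H1}
The restriction $H^1(E)\to H^1(W')$ is surjective.
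\end{lem}

\begin{proof}
Apply Lemma \ref{transfer} to $Z=E\times W'$. For $a\in H^1(W')$ we show
that $\widehat a=\mathrm{tr}(\pr_2^*a)$ restricts to $a$.

The map $\ev$ is transverse to $V_+$, so $\U_+=\ev^{-1}(V_+)$ is a
4-manifold. The map $\ev\colon\U_+\to V_+$ is proper over
$V_+\setminus B$, and this set is connected by Claim \ref{small}. The
degree of the map over this set is one, as is seen over $\{r>3\}$. By the
same claim, every class in $H_1(W')$ is represented by an embedded loop
$l$ in the interior of $W'$ which avoids $B$ and is transverse to
$\ev|_{\U_+}$. Then $\ev\colon\U\to E$ is transverse to $l$, and
$\ev^{-1}(l)$ is a closed 1-manifold mapped to $l$ with odd degree. On it
we have $\varphi=\ev$. Taking for $b$ in Lemma \ref{transfer} (i) the Thom
class of $l$ in $E\setminus B$, we get
\[
\langle\widehat a,[l]\rangle
=\langle\varphi^*a,[\ev^{-1}(l)]\rangle=\langle a,[l]\rangle .
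\qedhere
\]
\end{proof}

\begin{lem}\label{H2}
Let $\rho\colon\pi_1(E)\to Q$ be a homomorphism to a finite group, and let
$c\in H^2(Q)$. If $\rho^*c\in H^2(E)$ vanishes on $W'$, then
$\rho^*c=0$.
\end{lem}

\begin{proof}
Let $\mathcal Q\to E$ be the principal $Q$-bundle defined by $\rho$. Let
$Z$ be the space of triples $(x,v,\iota)$, where $x\in E$, $v\in W'$, and
$\iota\colon\mathcal Q_x\to\mathcal Q_v$ is a $Q$-equivariant bijection.
It is a finite covering of $E\times W'$. Given a point of $\U$, join the
marked point to $V_+$ by a path in the domain of the sphere, and continue
to $W'$ along the $r$-line. The domain is simply connected, so the
parallel transport in $\mathcal Q$ does not depend on the choice of the
path. This defines a continuous lift $f\colon\U\to Z$ of $(\ev,\varphi)$.

The bundles $\pr_1^*\mathcal Q$ and $\pr_2^*(\mathcal Q|_{W'})$ are
isomorphic by the definition of $Z$. Hence
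$\pr_1^*(\rho^*c)=\pr_2^*(\rho^*c|_{W'})=0$. By Lemma \ref{transfer} (ii),
$\pr_1^*$ is injective.
\end{proof}

\begin{thm}\label{obstr}
Let $W_\pm$ be connected Liouville fillings of a closed connected contact
3-manifold $Y$ such that $H^1(W_+\cup_YW_-;\mathbb R)=0$. Suppose that
$M(W_+,W_-)$ is weakly fillable. Then a homomorphism from $\pi_1(Y)$ to a
finite 2-group factors through $\pi_1(W_+)$ if and only if it factors
through $\pi_1(W_-)$.
\end{thm}

\begin{proof}
We show that every homomorphism $\rho$ from $\pi_1(W_+)=\pi_1(W')$ to a
finite 2-group $Q$ factors through $\pi_1(E)$. As in Stallings' theorem
\cite{St}, we use induction on a central series. The case $Q=1$ is
trivial. Otherwise choose a central subgroup $\Z_2\subset Q$, put
$\overline Q=Q/\Z_2$, and let $c\in H^2(\overline Q)$ be the class of the
extension. By induction, the reduction of $\rho$ is the restriction of a
homomorphism $\overline\rho\colon\pi_1(E)\to\overline Q$. The class
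$\overline\rho^{\,*}c$ is the obstruction to lifting $\overline\rho$ to
$Q$. It vanishes on $W'$, where the lift $\rho$ exists. By Lemma \ref{H2},
$\overline\rho$ lifts to a homomorphism $\rho'\colon\pi_1(E)\to Q$. On
$\pi_1(W')$ the lifts $\rho$ and $\rho'$ differ by a homomorphism to
$\Z_2$, which extends to $\pi_1(E)$ by Lemma \ref{H1}. Multiplying $\rho'$
by this extension, we complete the induction.

The embeddings $Y\subset V_+\subset E$ and $Y\subset V_-\subset E$ are
homotopic through the region $\{r>3\}$. So a homomorphism from $\pi_1(Y)$
to $Q$ which factors through $\pi_1(W_+)$, and hence through $\pi_1(E)$,
also factors through $\pi_1(W_-)$. The converse follows by interchanging
$W_+$ and $W_-$.
\end{proof}

Note that the hypothesis on $H^1$ was used only to find $\eta$. For strong
fillings one can take $\eta=0$, and the hypothesis is not needed.

\section{Fillability of contact 5-manifolds}

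\begin{thm}\label{main}
Let $s_n$ and $s_-$ be the positive factorizations of Theorem
\ref{words}. The closed contact 5-manifolds $M_n=M(s_n,s_-)$ have the
following properties:
\begin{itemize}
\item[(i)] $M_n$ is Stein fillable for $n\in N_0$;
\item[(ii)] $M_n$ has no weak symplectic filling for $n\in N_1$.
\end{itemize}
\end{thm}

\begin{proof}
Part (i) follows from Theorem \ref{words} (ii) and Claim \ref{stein}.

Let $n\in N_1$, $W_+=W_{s_n}$, and $W_-=W_{s_-}$. A page $F\subset Y$ is a
regular fibre of both fibrations. So $\pi_1(Y)\to\pi_1(W_+)$ is
surjective, and $\pi_1(W_+\cup_YW_-)$ is a quotient of
$\pi_1(W_-)=\Pi(s_-)$. By Theorem \ref{words} (i), we have
$H^1(W_+\cup_YW_-;\mathbb R)=0$.

The homomorphism $\pi_1(F)\to Q$ of Theorem \ref{words} (iii) descends to
$\pi_1(W_-)$. The composition $\pi_1(Y)\to\pi_1(W_-)\to Q$ is non-trivial
on a vanishing cycle of $s_n$ lying in $F$. This cycle is contractible in
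$W_+$, so the composition does not factor through $\pi_1(W_+)$. By Theorem
\ref{obstr}, $M_n$ is not weakly fillable.
\end{proof}

A pair of positive factorizations is a finite object: each factor can be
written as a word in a fixed finite set of generators of $\Mod(F)$.

\begin{cor}\label{cor}
Let $\mathcal K$ be a class of closed contact 5-manifolds which contains
all the Stein fillable ones and consists of weakly fillable ones. Then no
algorithm decides, given two positive factorizations $s_+$, $s_-$ with the
same product, whether $M(s_+,s_-)\in\mathcal K$, even when $F$ and $s_-$
are fixed as in Theorem \ref{words}. In particular, Stein, Liouville,
strong, and weak fillability are undecidable in dimension five.
\end{cor}

\begin{proof}
Such an algorithm would make the set $\{n\mid M_n\in\mathcal K\}$
recursive. By Theorem \ref{main}, this set contains $N_0$ and is disjoint
from $N_1$, which contradicts the choice of $N_0$ and $N_1$.
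\end{proof}

The same conclusion holds for any other encoding of contact manifolds into
which the construction of section \ref{contact} can be translated
algorithmically.

\begin{cor}\label{cr}
No algorithm decides whether the contact structure of $M(s_+,s_-)$ is
induced by an integrable strictly pseudoconvex CR structure.
\end{cor}

\begin{proof}
A Stein filling induces such a CR structure on its boundary. Conversely,
by Rossi's theorem (see \cite[Chapter 5]{CE}), a closed strictly
pseudoconvex CR manifold of dimension at least five bounds a Stein space
with isolated singularities. A resolution of these singularities by
blow-ups carries a K\"ahler form which agrees with the Stein form near the
boundary, so it is a strong filling. Thus Corollary \ref{cor} applies.
\end{proof}

\end{document}
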